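# Two-sided Bernstein–Sato theory for direct summands, and the Levasseur–Stafford conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a direct summand of a polynomial or power series ring in characteristic zero. Àlvarez Montaner, Huneke and Núñez-Betancourt proved that Bernstein–Sato polynomials exist in $R$ and that $R_f$ has finite length over the ring $D_R$ of differential operators. We prove two-sided versions of both results, and deduce Bernstein's inequality for all faithful $D_R$-modules. Faithfulness cannot be dropped: we give rings of invariants of $\mathrm{SL}_2\times\mathbb G_m$ for which $D_R$ is not simple and Bernstein's inequality fails. This disproves the Levasseur–Stafford simplicity conjecture. We also prove the conjecture under an inequality on weights that holds, up to trivial summands, for all but finitely many representations of each simple group.

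## 1. Introduction

Throughout, $K$ is a field of characteristic zero and $S$ is $K[x_1,\dots,x_n]$ or $K[[x_1,\dots,x_n]]$. A *direct summand* is a $K$-subalgebra $R\subseteq S$ with an $R$-linear retraction $\beta:S\to R$. We write $D_R$ for the ring of $K$-linear differential operators on $R$. For $0\ne f\in R$ we put $D_R[f^{-1}]=R_f\otimes_RD_R$.

For a $D_R$-module $M$, let $\operatorname{GKdim}M$ be the supremum of $\limsup_k \log(\dim F^kv)/\log k$ over nonzero $v\in M$ and finite-dimensional subspaces $F\subseteq D_R$ containing $1$. *Bernstein's inequality* for $M$ is the statement $\operatorname{GKdim}M\ge\dim R$.

### Previous results

The main characteristic zero results of [AHN] are that $R_f$ and $H^i_I(R)$ have finite length over $D_R$, and that every nonzero $f$ satisfies an equation $\delta(k)(f^{k+1})=b(k)f^k$ for all $k\in\mathbb Z$, with $\delta\in D_R[s]$ and $0\neq b\in K[s]$. This one-sided theory was extended to $V$-filtrations in [A+1].

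Jeffries and Lieberman [JL] introduced the stronger *sandwich equation*
$$\sum_j\alpha_j(k)\,f^{k+1}\,\gamma_j=b(k)\,f^k\qquad(k\in\mathbb Z).\tag{1}$$
This is an identity of operators in $D_R[f^{-1}]$, with $\alpha_j\in D_R[s]$, $\gamma_j\in D_R$ and $0\ne b\in K[s]$. They proved existence for smooth rings, and for graded rings under hypotheses of *linear simplicity*, a quantitative form of simplicity of $D_R$. They left open whether $D_R$ is linearly simple for every graded direct summand.

In characteristic zero, Bernstein's inequality is known for particular families of singular rings. These include invariants of finite groups [A+2], Segre products of polynomial rings [JL], and most Braverman–Kazhdan spaces of maximal parabolic subgroups [Hs].

Levasseur and Stafford [LS] asked whether $D_R$ is simple when $R$ is the ring of invariants of a representation of a reductive group. Smith and Van den Bergh [SV] stated this as a conjecture, conjectured more generally that simplicity passes from $D_S$ to $D_R$, and proved the graded polynomial case in positive characteristic. In characteristic zero the conjecture is known for finite groups [Kan], tori [MV], the classical rings of invariants [LS], and some representations of $\mathrm{SL}_2$ [VdB]. Simplicity would force every nonzero $H^i_I(R)$ to be faithful. Hochster and Jeffries [HJ] proved faithfulness of the top nonvanishing one.

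### New results

**Theorem A.** *Let $R$ be any direct summand of $S$, and let $0\ne f\in R$.*

1. *$D_R[f^{-1}]$ has finite length as a $D_R$-bimodule. In particular, chains of two-sided ideals in $D_R$ have bounded length.*
2. *$f$ satisfies a sandwich equation (1). If $S$ is a polynomial ring, $b$ can be chosen with rational roots.*
3. *Bernstein's inequality holds for every $D_R$-module $M$ with $\operatorname{Ann}_RM=0$.*

This contains the existence and finiteness statements of [AHN] quoted above. Applying (1) to $1\in R$ gives the one-sided equation, with $\delta=\sum\alpha_j\gamma_j(1)$. A submodule $E\subseteq R_f$ is recovered from the sub-bimodule $\{u: u(R)\subseteq E\}$ by evaluation at $1$. So $R_f$ has finite length, and by the Čech complex so does $H^i_I(R)$.

The hypothesis in part 3 cannot be removed.

**Theorem B.** *Let $m\ge2$, and let $S$ be the polynomial ring in the entries of a $2\times4$ matrix and in variables $u_1,\dots,u_m$. Let $\mathrm{SL}_2$ act on the matrix by left multiplication. Let $\mathbb G_m$ act with weight $m$ on its entries and weight $-2$ on the $u_j$. Put $R=S^{\mathrm{SL}_2\times\mathbb G_m}$, with homogeneous maximal ideal $R_+$.*

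*Then $\dim R=m+4$, and there is an ideal $I$ such that $M=H^{m+1}_I(R)$ satisfies*
$$M\ne0,\qquad R_+M=0,\qquad \operatorname{GKdim}M\le3 .$$
*Hence $D_R$ is not simple, and Bernstein's inequality fails. Moreover, $b(0)=0$ in every equation (1) with $0\neq f\in R_+$.*

This answers the questions of [LS] and [JL] negatively and disproves both conjectures of [SV].

The conjecture is nevertheless true for most representations. Let $G$ be a complex reductive group, possibly disconnected, with Lie algebra $\mathfrak g$ and maximal torus $T$. For a representation $V$ and a cocharacter $\lambda$ of $T$, put
$$\rho_V(\lambda)=\sum_\chi\max(\langle\chi,\lambda\rangle,0),$$
where $\chi$ runs over the weights of $V$ with multiplicity.

**Theorem C.** *Let $R=\mathbb C[V]^G$, and suppose that*
$$\rho_V(\lambda)>\rho_{\mathfrak g}(\lambda)\quad\text{for all }\lambda\ne0.\tag{$*$}$$
*Then every nonzero $f\in R$ satisfies an equation (1) in which all roots of $b$ are negative rational numbers. The ring $D_R$ is simple, and every nonzero $D_R$-module satisfies Bernstein's inequality.*

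By the criterion of [JL, Theorem 1.3(1)], the statement about roots also shows that $D_R$ is linearly simple. The strict inequality in $(*)$ cannot be replaced by a weak one (Remark 6).

**Corollary D.** *The conclusions of Theorem C hold in each of the following cases, where $G$ is connected and semisimple.*

1. *$\dim V/V^{G_i}\ge C$ for each simple factor $G_i$, where $C$ is a constant depending only on $G$. For simple $G$, this covers all but finitely many $V$ with $V^G=0$.*
2. *$V=\mathfrak g\oplus V'$, where $V'$ has finite kernel. This includes the invariants of two or more square matrices under simultaneous conjugation.*
3. *$G=\mathrm{SL}_2$ and $V$ is arbitrary.*

We do not decide simplicity for the remaining representations of semisimple groups.

### Standard facts

We use the following without further comment.

- A differential operator between modules extends uniquely to any localization. It therefore acts on Čech complexes and local cohomology, compatibly with composition.
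- If $\delta\in D_S$, then $\tilde\delta:=\beta\circ\delta|_R$ lies in $D_R$ and has order at most that of $\delta$ [AHN, Lemma 3.1].
- Every nonzero two-sided ideal of $D_R$ contains a nonzero element of $R$, by taking repeated commutators with elements of $R$.

## 2. Proof of Theorem A

We represent operators by their kernels, which are local cohomology classes along a diagonal. This idea goes back to Sato, and [Je] develops it for singular rings. We then apply the splitting method of [AHN] in both sets of variables.

### 2.1. Splitting the canonical module

The ring $R$ is a Noetherian normal domain, and it is Cohen–Macaulay [HH]. Let $d=\dim R$.

In the polynomial case $R$ is finitely generated [Ha], and we choose a Noether normalization $P=K[t_1,\dots,t_d]$. In the power series case $R$ is local with residue field $K$. It is complete, being a direct summand of the $\mathfrak m_R$-adically complete module $S$. We then take $P=K[[t_1,\dots,t_d]]$ for a system of parameters.

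In both cases $R$ is finite and projective over $P$, hence free, of rank $\ell$ say. (In the polynomial case this uses the Quillen–Suslin theorem.) Put $\omega=\operatorname{Hom}_P(R,P)$.

**Lemma 1.** *There are $R$-linear maps $\iota':\omega\to S$ and $\beta':S\to\omega$ with $\beta'\iota'=\mathrm{id}$.*

*Proof.* The canonical module $\omega$ is isomorphic to an ideal $\mathfrak a$ with $\mathfrak a=(R:(R:\mathfrak a))$, where colons are taken in the fraction field. Let $g$ be the greatest common divisor of the elements of $\mathfrak a$ in the factorial ring $S$.

If $z\in(R:\mathfrak a)$, then $zg\in S$. Hence $z\beta(gh)=\beta(zgh)\in R$ for all $h\in S$. It follows that $\beta(gS)\subseteq\mathfrak a$. Take $\iota'(w)=w/g$ and $\beta'(h)=\beta(gh)$. ∎

Fix a $P$-basis of $R$ and the dual basis of $\omega$. The differential operators on the $P$-module $R$ form the ring $\mathcal A=\operatorname{Mat}_\ell(D_P)$, which contains $D_R$. Differential operators on the $P$-module $\omega$ are likewise matrices over $D_P$.

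Let $\dagger$ denote the formal adjoint, the anti-automorphism that fixes functions and negates partial derivatives. For an operator $\epsilon=(\epsilon_{ij})$ on $\omega$, define $\epsilon^*=(\epsilon_{ji}^\dagger)\in\mathcal A$. The map $*$ reverses products. It sends multiplication by $r\in R$ on $\omega$ to multiplication by $r$ on $R$. Thus $[\epsilon^*,r]=-[\epsilon,r]^*$, and so $*$ sends differential operators of the $R$-module $\omega$ into $D_R$. In particular,
$$\epsilon^\sharp:=(\beta'\epsilon\iota')^*\in D_R\qquad\text{for all }\epsilon\in D_S.$$

### 2.2. Kernels

Let $P^{(2)}$ and $S^{(2)}$ be the polynomial, respectively power series, rings in the doubled variables $(t,t')$ and $(x,x')$. Put
$$\Delta=(t_1-t_1',\dots,t_d-t_d'),\qquad L=R\otimes_PP^{(2)}\otimes_P\omega,\qquad N=H^d_\Delta(S^{(2)}).$$
Here $R$ is attached to the unprimed variables and $\omega$ to the primed ones. The ring $R$ always acts through the unprimed variables.

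Let $\eta_0\in H^d_\Delta(P^{(2)})$ be the class of $\prod(t_i-t_i')^{-1}$. Its derivatives with respect to $t$ form a $P$-basis of $H^d_\Delta(P^{(2)})$. So $u\mapsto(u\otimes1)\eta_0$ identifies $D_P$ with this module.

We have $(1\otimes\epsilon)\eta_0=(\epsilon^\dagger\otimes1)\eta_0$, as one checks on functions and on partial derivatives. Hence $\delta\otimes\epsilon$ acts on $D_P$ by $u\mapsto\delta u\epsilon^\dagger$. Passing to matrices gives
$$H^d_\Delta(L)=\mathcal A,\qquad(\delta\otimes\epsilon)\cdot u=\delta u\epsilon^*\tag{2}$$
for operators $\delta$ on $R$ and $\epsilon$ on $\omega$.

The inclusion $R\subseteq S$ and the map $\iota'$ induce $i:L\to S^{(2)}$. We also have a map $p:S^{(2)}\to L$, linear over both $R$ and $P^{(2)}$, such that
$$p\big(g(x)h(x')\big)=\beta(g)\otimes\beta'(h).$$
In the polynomial case $p=\beta\otimes\beta'$. In the power series case $p$ is the composite
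$$S[[x']]\xrightarrow{\,p_1\,}R[[x']]=R\otimes_PK[[x']][[t]]\xrightarrow{\,p_2\,}R\otimes_P\omega[[t]]=L,$$
where $p_1$ applies $\beta$ to coefficients and $p_2$ applies $\beta'$ to coefficients.

For $\delta,\epsilon\in D_S$ we have $p\circ(\delta\otimes\epsilon)\circ i=\tilde\delta\otimes\beta'\epsilon\iota'$ on $R\otimes_K\omega$. In the polynomial case this space is $L$. In the power series case it is dense in $L$, and both sides are differential operators on a finite $P^{(2)}$-module, hence continuous. So the equality holds on $L$ in both cases.

Now take $H^d_\Delta$ and localize at $f=f(x)$. We obtain $R_f$-linear maps $i:\mathcal A_f\to N_f$ and $p:N_f\to\mathcal A_f$. By (2),
$$p\big((\delta\otimes\epsilon)\,i(u)\big)=\tilde\delta\,u\,\epsilon^\sharp\qquad\big(u\in D_R[f^{-1}]\big).\tag{3}$$
In particular $p(i(u))=u$.

**Lemma 2.** *For $Q\in D_{S^{(2)}}$ and $e\ge1$ there are finitely many $\alpha_j,\gamma_j\in D_R$ such that*
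$$p(Q\,i(u))=\sum_j\alpha_ju\gamma_j$$
*for all $u\in D_R[f^{-1}]$ killed by $\Delta^e$.*

*Proof.* In the polynomial case $D_{S^{(2)}}=D_S\otimes_KD_S$, so (3) applies.

In the power series case we may assume $Q=h\,\partial_x^\mu\partial_{x'}^\nu$, with $h=\sum_\kappa a_\kappa(x)\,x'^\kappa$. The operators $\widetilde{a\partial^\mu}$, for $a\in S$, form a $P$-submodule of $\mathcal A$ of bounded order. This submodule is therefore generated by finitely many elements $\widetilde{g_l\partial^\mu}$. Write
$$\widetilde{a_\kappa\partial^\mu}=\sum_lc_{\kappa l}\,\widetilde{g_l\partial^\mu}\quad(c_{\kappa l}\in P),\qquad h_l=\sum_\kappa c_{\kappa l}\,x'^\kappa\in K[[t,x']].$$
Comparing coefficients shows that $p_1\circ h\partial_x^\mu$ and $p_1\circ\sum_lh_lg_l\partial_x^\mu$ agree on $R[[x']]$. This ring contains $\partial_{x'}^\nu i(L)$. So we may replace $h$ by $\sum h_lg_l$ without changing $p\circ Q\circ i$.

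The element $\partial_x^\mu\partial_{x'}^\nu i(u)$ is killed by $\Delta^{e+|\mu|+|\nu|}$. Since $K[[t,x']]=K[[x']][[t-t']]$, each $h_l$ is congruent modulo this ideal to a polynomial in $t$ over $K[[x']]$. We may therefore replace $Q$ by an element of $D_S\otimes_KD_S$, and (3) applies again. ∎

### 2.3. Parts 1 and 2

We use the following classical facts over polynomial and power series rings in characteristic zero ([Bj, Chapters 1 and 3], [MN, §3], [Ly, §2]). The module $N_f$ is holonomic, and so has finite length over $D_{S^{(2)}}$. For every $\eta\in N_f$ there are $Q\in D_{S^{(2)}}[s]$ and $0\ne b\in K[s]$ with
$$Q(k)\,f^{k+1}\eta=b(k)\,f^k\eta\qquad(k\in\mathbb Z).\tag{4}$$

In the polynomial case $b$ can be taken with rational roots. Over $\mathbb C$ this holds because $N_f$ underlies a mixed Hodge module, so its $V$-filtration along $f$ is indexed by $\mathbb Q$ [Sa]. For general $K$, the polynomials $t_i$ and $f$ and a Čech representative of $\eta$ are defined over a subfield that embeds in $\mathbb C$. For fixed $b\in\mathbb Q[s]$, the existence of $Q$ is a linear condition and is unaffected by field extension.

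Let $E\subseteq D_R[f^{-1}]$ be a sub-bimodule. Lemma 2 gives $p(D_{S^{(2)}}\,i(E))=E$. Thus $E\mapsto D_{S^{(2)}}\,i(E)$ preserves strict inclusions, and part 1 follows.

For part 2, take $\eta=i(1)$ in (4), so that $f^k\eta=i(f^k)$. Every $f^k$ is killed by $\Delta$, since $t_j-t_j'$ acts as the commutator with $t_j$. Apply $p$ to (4), and use Lemma 2 with $e=1$ for each coefficient of $Q(s)$. The result is (1).

### 2.4. Part 3

We adapt Joseph's proof of Bernstein's inequality, in the spirit of [A+2] and [JL].

The derivations $\partial_i=\partial/\partial t_i$ extend to the fraction field of $R$. Since $R$ is finite over $P$, there is $0\ne c\in R$ with $c\,\partial_i(R)\subseteq R$ for all $i$. Replacing $c$ by $c^2$, we may assume also that $\partial_i(c)\in R$.

Take an equation (1) for $c$, and choose $e\ge0$ with $b(k)\ne0$ for all integers $k\ge e$. Let $F\subseteq D_R$ be spanned by the elements $1,\ c,\ ct_i,\ c\partial_i,\ \partial_i(c)$, the $\gamma_j$, and the coefficients of the $\alpha_j$. Then
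$$c^k\in Fc^{k+1}F\qquad(k\ge e).\tag{5}$$

Let $W_k$ be the span of the products of at most $k$ of the operators $t_i,\partial_i$. It has dimension $\binom{k+2d}{2d}$. Since $c^{a+1}\partial_ic^{-a}=c\partial_i-a\,\partial_i(c)$, we have $c^{a+1}W_1c^{-a}\subseteq F$ for every $a\in\mathbb Z$. Multiplying $k$ such inclusions gives
$$c^{a+k}W_kc^{-a}\subseteq F^k.$$

Let $3k\ge e$ and $0\ne w\in W_k$, and put $w'=c^{2k}wc^{-k}\in F^k$. At most $k$ commutators with the $t_i$ and $\partial_i$ turn $w$ into a nonzero scalar, so $1\in W_kwW_k$. Therefore
$$c^{3k}\in(c^{3k}W_kc^{-2k})\,w'\,(c^kW_k)\subseteq F^kw'F^k.$$
By (5), $c^e\in F^{4k}w'F^{4k}$.

Since $\operatorname{Ann}_RM=0$, there is $v\in M$ with $c^ev\ne0$. Then $w'F^{4k}v\ne0$. So $w\mapsto w'$ embeds $W_k$ in $\operatorname{Hom}_K(F^{4k}v,F^{5k}v)$, and
$$\dim F^{5k}v\ \ge\ \binom{k+2d}{2d}^{1/2}\ \ge\ \frac{k^d}{\sqrt{(2d)!}}.$$
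Hence $\operatorname{GKdim}M\ge d$. This completes the proof of Theorem A. ∎

## 3. Proof of Theorem B

The $\mathrm{SL}_2$-invariants of a $2\times4$ matrix are generated by its six $2\times2$ minors, subject to the Plücker relation. After naming the minors and adjusting a sign, they form the ring
$$A=K[x_1,x_2,x_3,y_1,y_2,y_3]/(q),\qquad q=x_1y_1+x_2y_2+x_3y_3.$$
Give the $x_i$ and $y_i$ degree $1$, and put $B=K[u_1,\dots,u_m]$. Then
$$R=(A\otimes B)^{\mathbb G_m}=\bigoplus_{k\ge0}A_k\otimes B_{mk}.$$
This is the homogeneous coordinate ring of $\mathrm{Gr}(2,4)\times\mathbb P^{m-1}$ embedded by $\mathcal O(1,m)$. So $\dim R=m+4$.

Put $\mathfrak x=(x_1,x_2,x_3)$. Singh [Si] used the same hypersurface and ideal over $\mathbb Z$ to produce torsion in local cohomology. We need the following characteristic zero computation.

**Lemma 3.** *The module $H^2_{\mathfrak x}(A)$ is concentrated in degrees $\ge-1$, and $H^3_{\mathfrak x}(A)$ is concentrated in degrees $\le-3$. The grading by $y$-degree decomposes $H^2_{\mathfrak x}(A)_{-1}$ into pieces of dimension $\binom{a+2}2$ in $y$-degree $a+1$, for $a\ge0$.*

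*Proof.* The only nonzero local cohomology module of $K[x,y]$ with support in $\mathfrak x$ is $H=H^3_{\mathfrak x}(K[x,y])$. So there is an exact sequence
$$0\to H^2_{\mathfrak x}(A)\to H(-2)\xrightarrow{\,q\,}H\to H^3_{\mathfrak x}(A)\to0.$$
Identify $H$ with $K[y_1,y_2,y_3,z_1,z_2,z_3]$ by the $K[y]$-linear map $x^{-\mu-(1,1,1)}\mapsto z^\mu/\mu!$. Then $x_i$ acts as $\partial/\partial z_i$, and $q$ acts as $\sum y_i\,\partial/\partial z_i$.

This is the raising operator of a locally finite action of $\mathfrak{sl}_2$, whose lowering operator is $\sum z_i\,\partial/\partial y_i$. A polynomial of bidegree $(a,b)$ in $(y,z)$ has weight $a-b$. Its degree is $a-b-3$ in $H$ and $a-b-1$ in $H(-2)$.

In characteristic zero, the kernel of the raising operator has weights $\ge0$ and its cokernel has weights $\le0$. This gives both degree bounds.

The degree $-1$ part of the kernel lies in the bidegrees $(a,a)$. The raising operator maps bidegree $(a,a)$ onto bidegree $(a+1,a-1)$. Its kernel there has dimension
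$$\binom{a+2}2^2-\binom{a+3}2\binom{a+1}2=\binom{a+2}2.$$
The $y$-degree is shifted by $1$ because $q$ has $y$-degree $1$. ∎

Let $I\subseteq R$ be generated by all the elements $x_iu_j^m$. Their Čech complex on $R$ is the $\mathbb G_m$-invariant part of their Čech complex on $A\otimes B$. The complement of their zero set in $\operatorname{Spec}(A\otimes B)$ is $U_1\times U_2$, where
$$U_1=\operatorname{Spec}A\smallsetminus V(\mathfrak x),\qquad U_2=\mathbb A^m\smallsetminus\{0\}.$$
Hence $M=H^{m+1}_I(R)=H^m(U_1\times U_2,\mathcal O)^{\mathbb G_m}$.

The only nonzero cohomology groups of $\mathcal O_{U_2}$ are $H^0=B$ and
$$H^{m-1}=E:=(u_1\cdots u_m)^{-1}K[u_1^{-1},\dots,u_m^{-1}].$$
The Künneth formula gives
$$M=\bigoplus_{k\in\mathbb Z}\Big(H^2_{\mathfrak x}(A)_k\otimes E_{mk}\ \oplus\ H^{m+1}_{\mathfrak x}(A)_k\otimes B_{mk}\Big).$$

The second term is always zero. For $m\ge3$ this holds because $\mathfrak x$ has three generators. For $m=2$, a nonzero term would need both $k\le-3$ and $k\ge0$.

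In the first term, the left factor vanishes for $k<-1$ and the right factor vanishes for $k>-1$. Since $E_{-m}$ is one-dimensional,
$$M\cong H^2_{\mathfrak x}(A)_{-1}\ne0.$$
The graded $R$-module $M$ is thus concentrated in a single degree, so $R_+M=0$.

Now $M$ is a $D_R$-module. Its annihilator in $D_R$ is a two-sided ideal that contains $R_+$ and does not contain $1$. So $D_R$ is not simple. If $f\in R_+$, then (1) at $k=0$ shows that $b(0)$ kills $M$, whence $b(0)=0$.

Finally, $R$ and $M$ are also graded by $y$-degree, and each element of $D_R$ is a finite sum of operators homogeneous for this grading. So a finite-dimensional subspace $F\subseteq D_R$ raises $y$-degree by a bounded amount. Lemma 3 gives $\dim F^kv=O(k^3)$ for all $v\in M$. Thus $\operatorname{GKdim}M\le3$. ∎

## 4. Proof of Theorem C

Here $S=\mathbb C[V]$. Let $G_c$ be a maximal compact subgroup of $G$ containing the compact form of $T$. We take $\beta$ to be the Reynolds operator,
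$$\beta(h)(v)=\int_{G_c}h(gv)\,dg,$$
where $dg$ is a left-invariant algebraic volume form on $G$, normalized to have integral $1$ over $G_c$. Put
$$Y=G\times V,\qquad W=V\times V,\qquad a:Y\to W,\quad a(g,v)=(gv,v),$$
and let $\Omega=dg\wedge dv$. By resolution of singularities, there is a smooth variety $Z$, possibly disconnected, that contains $Y$ as a dense open subset and on which $a$ extends to a projective morphism $\pi:Z\to W$.

The pushforward of $\Omega$ plays the role of the kernel of $\beta$. We show that $(*)$ makes $\Omega$ regular on $Z$, and that regularity forces negative roots.

### 4.1. The form $\Omega$ has no poles

Benoist and Kobayashi [BK] used the functions $\rho_V$ and volume estimates of the following kind to study temperedness. For semisimple $G$, condition $(*)$ is also the positivity of monopole dimensions in the formula of Gaiotto and Witten [GW].

**Lemma 4.** *If $(*)$ holds, then $\Omega$ extends to a regular form on $Z$.*

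*Proof.* Let $\mathfrak a$ be the real span of the cocharacters of $T$. The function $\rho_V-\rho_{\mathfrak g}$ is linear on each cone of a finite rational fan in $\mathfrak a$. So $(*)$ gives $\rho_V(\lambda)-\rho_{\mathfrak g}(\lambda)\ge\varepsilon|\lambda|$ on $\mathfrak a$, for some $\varepsilon>0$.

Let $\mathbb B\subset V$ be a ball about $0$ for a $G_c$-invariant Hermitian norm. Up to a constant, $|\Omega\wedge\overline\Omega|$ is the product of a Haar measure $\mu$ on $G$ and Lebesgue measure on $V$. The mass of $a^{-1}(\mathbb B\times\mathbb B)$ is therefore a constant times
$$\int_G\operatorname{vol}(\mathbb B\cap g^{-1}\mathbb B)\,d\mu(g).$$

The integrand is $G_c$-bi-invariant, and $G_c$ meets every component of $G$. Take $g=\exp\lambda$ with $\lambda\in\mathfrak a$. On $\mathbb B\cap g^{-1}\mathbb B$, the coordinate along a weight vector of weight $\chi$ is bounded by a constant times $\min(1,e^{-\langle\chi,\lambda\rangle})$. So the integrand is $O(e^{-2\rho_V(\lambda)})$.

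In the Cartan decomposition of the identity component, Haar measure has density proportional to
$$\prod_{\alpha>0}\sinh^2\langle\alpha,\lambda\rangle\le e^{2\rho_{\mathfrak g}(\lambda)}$$
[Kn, Proposition 5.28]. The integral is thus at most a constant times $\int_{\mathfrak a}e^{-2\varepsilon|\lambda|}\,d\lambda$, which is finite.

Every point of $Z$ has a neighbourhood that maps into some $\mathbb B\times\mathbb B$. So the rational top form $\Omega$ is locally square integrable on $Z$, and therefore has no poles. ∎

### 4.2. A functional equation with negative roots

Fix $0\ne f\in R$. Regard $f$ as a function of the second coordinate of $W$, and use the same letter for its pullback to $Z$. Let $Y'\subseteq Y$ be the affine open set where $f\ne0$. Write $D_{Y'\to W}=\mathcal O(Y')\otimes_{\mathcal O(W)}D_W$ for the transfer bimodule, and $\omega(Y')$ for the right $D_{Y'}$-module of top forms.

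**Lemma 5.** *There are $Q\in D_W[s]$ and a nonzero $b\in\mathbb Q[s]$, all of whose roots are negative rational numbers, such that*
$$b(k)\,f^k\Omega\otimes1=f^{k+1}\Omega\otimes Q(k)\quad\text{in }\ \omega(Y')\otimes_{D_{Y'}}D_{Y'\to W}$$
*for all $k\in\mathbb Z$.*

*Proof.* We adapt Kashiwara's direct image argument [Kas]. Let $\mathcal N=\mathcal D_Z[s]f^s$. Let $\sigma$ be the injective $\mathcal D_Z$-linear map $h(s)f^s\mapsto h(s+1)f^{s+1}$, so that $\sigma s=(s+1)\sigma$. By [Kas], there is a nonzero polynomial $b_0$ with negative rational roots such that $b_0(s)\mathcal N\subseteq\sigma\mathcal N$. Equivalently, $b_0(s)=\sigma\tau$ for a $\mathcal D_Z$-linear endomorphism $\tau$ of $\mathcal N$.

Since $\pi$ is projective, the direct image
$$H^0\big(Z,(\omega_Z\otimes\mathcal N)\otimes^{\mathbf L}_{\mathcal D_Z}\mathcal D_{Z\to W}\big)$$
is a finitely generated right $D_W[s]$-module. This is the coherence theorem [HTT, Theorem 2.5.1] with a central parameter $s$. It follows by resolving with induced modules $\mathcal F\otimes\mathcal D_Z[s]$, for $\mathcal F$ coherent over $\mathcal O_Z$, whose direct images are $\mathbf R\pi_*\mathcal F\otimes\mathcal D_W[s]$.

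Restriction to $Y'$ maps this module, compatibly with $\sigma$, to
$$\mathbb M=\omega(Y')[s]f^s\otimes_{D_{Y'}}D_{Y'\to W},$$
on which $\sigma$ is bijective. The image $\Lambda$ is finitely generated, and $b_0(s)\Lambda\subseteq\sigma\Lambda$ because $b_0(s)=\sigma\tau$. By Lemma 4, $\Omega f^s$ is a global section of $\omega_Z\otimes\mathcal N$. Hence $\Lambda$ contains $\zeta=\Omega f^s\otimes1$.

Put $E=\zeta D_W[s]$. Since $\sigma\zeta=\zeta f$, we have $\sigma E\subseteq E$. So $E_\infty=\bigcup_{j\ge0}\sigma^{-j}E$ is an increasing union of submodules, and $\sigma E_\infty=E_\infty$.

The module $\Lambda'=\Lambda\cap E_\infty$ contains $\zeta$. It is finitely generated because $D_W[s]$ is Noetherian, so $\sigma^e\Lambda'\subseteq E$ for some $e\geq 0$. Moreover,
$$b_0(s)\Lambda'\subseteq\sigma\Lambda\cap E_\infty=\sigma\Lambda'.$$
Applying $\sigma^j$ gives $b_0(s+j)\sigma^j\Lambda'\subseteq\sigma^{j+1}\Lambda'$. With $b(s)=\prod_{j=0}^eb_0(s+j)$, we obtain
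$$b(s)\zeta\in\sigma^{e+1}\Lambda'\subseteq\sigma E=(\Omega f^{s+1}\otimes1)D_W[s].$$
Now specialize $s$ to $k$. ∎

### 4.3. From forms to operators

Choose coordinates $V=\mathbb C^n$, and write $(x,y)$ for the coordinates on $W$. Put $U=\mathbb R^n\smallsetminus\{f=0\}$ and $\Gamma=G_c\times U$. The manifold $\Gamma$ is totally real of maximal dimension in $Y'$, so algebraic vector fields on $Y'$ restrict to complex vector fields on $\Gamma$.

Fix $r\in R$ and $\psi\in C_c^\infty(U)$, and let $\varphi(x,y)=r(x)\psi(y)$. Consider the functional
$$\vartheta\otimes Q\longmapsto\int_\Gamma(Q\varphi)(gy,y)\,\vartheta$$
on $\omega(Y')\otimes_{\mathcal O(W)}D_W$. The module in Lemma 5 is the quotient of this space by the relations
$$-\mathrm{Lie}_\xi\vartheta\otimes Q=\sum_i\xi(w_i\circ a)\,\vartheta\otimes\partial_{w_i}Q,$$
where $\xi$ is a vector field on $Y'$ and the $w_i$ are the coordinates on $W$. The functional respects these relations, by Stokes' theorem and the chain rule. We may therefore apply it to the equation of Lemma 5.

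Write $Q(s)=\sum_j\delta_j\otimes\epsilon_j(s)$, where $\delta_j\in D_S$ acts on $x$ and $\epsilon_j\in D_S[s]$ acts on $y$. Integrating first over $G_c$ gives
$$b(k)\int_Uf^kr\,\psi\,dy=\sum_j\int_Uf^{k+1}\,\tilde\delta_j(r)\;\epsilon_j(k)(\psi)\,dy.$$
Integrate by parts. Since $\psi$ is arbitrary and $U$ is Zariski dense,
$$b(k)f^kr=\sum_j\epsilon_j(k)^\dagger\big(f^{k+1}\tilde\delta_j(r)\big)\quad\text{in }S_f.$$
This holds for every $r\in R$. Applying $\beta$ gives
$$b(k)f^k=\sum_j\widetilde{\epsilon_j(k)^\dagger}\;f^{k+1}\;\tilde\delta_j,$$
which is the required sandwich equation.

Since $b(0)\ne0$, the case $k=0$ shows that $1\in D_RfD_R$. Every nonzero two-sided ideal contains some nonzero $f\in R$, so $D_R$ is simple. Every nonzero $D_R$-module is then faithful, and Theorem A(3) gives Bernstein's inequality. ∎

### 4.4. Proof of Corollary D

*Case 1.* Write $\lambda=\sum\lambda_i$ according to the simple factors. The function $\rho_V$ is convex and invariant under the Weyl group. Averaging over the Weyl groups of the factors other than $G_i$ gives $\rho_V(\lambda)\ge\rho_V(\lambda_i)$.

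An irreducible $G_i$-summand of highest weight $\mu\ne0$ contributes at least $\max_w\langle w\mu,\lambda_i\rangle$ to $\rho_V(\lambda_i)$. Every nonzero Weyl orbit of $G_i$ spans the real weight space and sums to zero. By compactness, this maximum is at least $\kappa|\mu||\lambda_i|$, for a constant $\kappa>0$ depending only on $G$.

The sum of the $|\mu|$ over all irreducible $G_i$-summands tends to infinity with $\dim V/V^{G_i}$. On the other hand, $\rho_{\mathfrak g}(\lambda)$ is at most a fixed multiple of $\max_i|\lambda_i|$. So $(*)$ holds once $C$ is large.

*Case 2.* Here $\rho_V-\rho_{\mathfrak g}=\rho_{V'}$. For $\lambda\ne0$, the weights of $\lambda$ on $V'$ sum to zero and are not all zero. So $\rho_{V'}(\lambda)>0$.

*Case 3.* At the coroot, $\rho_{\mathfrak g}=2$. The value of $\rho_{\operatorname{Sym}^k\mathbb C^2}$ there is $1$ for $k=1$, is $2$ for $k=2$, and is at least $4$ for $k\ge3$. So $(*)$ holds unless $V/V^G$ is $0$, $\mathbb C^2$, $\mathbb C^2\oplus\mathbb C^2$ or $\operatorname{Sym}^2\mathbb C^2$. In those cases $R$ is a polynomial ring, and Theorem C for the trivial group applies. ∎

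**Remark 6.** Take $m=2$ in Theorem B, and write $z^+=\max(z,0)$. In suitable coordinates $\lambda=(a,b)$,
$$\rho_{\mathfrak g}=2|a|,\qquad\rho_V=4(a-b)^++4(-a-b)^++2b^+.$$
Then $\rho_V\ge2(|a|-b)+2b=\rho_{\mathfrak g}$ everywhere, with equality when $b=|a|$. Since $D_R$ is not simple here, Theorem C becomes false if $>$ is replaced by $\ge$ in $(*)$.
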